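\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\mathbf e}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Subconvexity for $GL(3)\times GL(2)$ $L$-functions]{The exponent $69/58$ for $GL(3)\times GL(2)$ $L$-functions in $t$-aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66}
\keywords{subconvexity, Rankin-Selberg $L$-functions, periods}

\begin{document}

\begin{abstract}
For a fixed Hecke-Maass cusp form $\pi$ for $SL(3,\Z)$ and a fixed holomorphic or Maass Hecke cusp form $f$ for $SL(2,\Z)$ we show that
$$
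L\left(\tfrac12+it,\pi\times f\right)\ll_{\pi,f,\varepsilon}(1+|t|)^{\frac32-\frac9{29}+\varepsilon}.
$$
\end{abstract}

\maketitle

\section{Introduction}

Fix a Hecke-Maass cusp form $\pi$ for $SL(3,\Z)$ and a Hecke cusp form $f$ for $SL(2,\Z)$, with normalized Fourier coefficients $\lambda_\pi$ and $\lambda_f$. The Rankin-Selberg $L$-function
$$
L(s,\pi\times f)=\sum_{n,r\geq1}\frac{\lambda_\pi(n,r)\lambda_f(n)}{(nr^2)^s},\qquad \mathrm{Re}(s)>1,
$$
is entire and has degree six. On the critical line convexity bounds it by $(1+|t|)^{3/2+\varepsilon}$, while the Lindel\"of hypothesis would replace $3/2$ by $0$. We obtain the exponent $69/58=1.1896\ldots$.

\begin{theorem}\label{mthm}
Let $\pi$ be a Hecke-Maass cusp form for $SL(3,\Z)$, and let $f$ be a holomorphic or Maass Hecke cusp form for $SL(2,\Z)$. Then
$$
L\left(\tfrac12+it,\pi\times f\right)\ll_{\pi,f,\varepsilon}(1+|t|)^{\frac{69}{58}+\varepsilon}.
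$$
\end{theorem}

Munshi \cite{Mu} broke convexity for this $L$-function by the delta method. His exponent is $3/2-1/42$ in the first preprint and $3/2-1/51$ in the published paper. Lin and Sun \cite{LS} reduced it to $27/20$, and Huang \cite{Hu} made their bound uniform in $f$. Han \cite{Ha} has recently obtained $9/7$ in the $GL(2)$ spectral aspect, and expects his method to give the same in the $t$-aspect. For self-dual $\pi$ the exponent $6/5$ is known in the spectral aspect \cite{LNQ}. Note that $69/58=6/5-3/290$.

We work with the period integral instead of the delta method. Averaging a period along a unipotent group goes back to Venkatesh \cite{Ve}. Localized test vectors, and Cauchy's inequality with a kernel concentrated near their centralizer, come from Nelson and Venkatesh \cite{NV} and Nelson \cite{Ne}. As $\pi$ is fixed the centralizer is unipotent, and we use a long piece of it. Estimating the resulting orbital integrals in absolute value would lead to the exponent $6/5$. Our main task is to find cancellation among them. We arrange them as a bilinear sum over integral points of the quadric $vw=1$ in six variables and apply Cauchy's inequality twice. This leaves two-dimensional exponential integrals, and the points can be grouped so that most of the phases have only non-degenerate critical points.

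\section{The set-up}

We may take $t$ large and positive. Put
$$
K=t^{1/29},\qquad R=K^6,\qquad T=t/R=K^{23},\qquad X=T^{1/2}.
$$
The bound to be proved is $T^{3/2}=tRK^{-1/2}$.

\begin{remark}[Notation]
We write $\alpha\ll A$ for $\alpha=O(At^\varepsilon)$. The symbols $O$ and $\asymp$ have their usual meaning, constants may depend on $\pi$ and $f$, and negligible means $O(t^{-A})$ for every $A$. A \emph{weight} is a smooth function with bounded support and bounded derivatives. The $E_{kl}$ are elementary matrices, $n(x)$ and $\bar n(x)$ are the upper and lower unipotent matrices in $GL(2)$, and $a(y)=\diag(y,1)$.
\end{remark}

By the approximate functional equation \cite[Chapter 5]{IK} it is enough to bound
$$
\mathcal S(N)=\sum_{n,r\geq1}\frac{\lambda_\pi(n,r)\lambda_f(n)}{(nr^2)^{1/2+it}}V\left(\frac N{nr^2}\right),\qquad N\ll t^3,
$$
for a weight $V$ on $[1,2]$. The Rankin-Selberg bounds give $\mathcal S(N)\ll N^{1/2}$, so we assume $N\geq T^3$.

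\subsection{Some subgroups}
Let $G=SL(3,\R)=PGL(3,\R)$ and $\Gamma=SL(3,\Z)$. Embed $H=GL(2,\R)$ by
$$
h\mapsto g_0^{-1}\diag(h,1)g_0,\qquad g_0=\begin{pmatrix}1&1&0\\1&2&0\\1&2&1\end{pmatrix}\in\Gamma,
$$
and let $\Gamma_H=GL(2,\Z)$. Then $H$ is the centralizer of $w_0v_0$, where $w_0={}^t(0,0,1)$ and $v_0=(1,2,1)$. A coset $\gamma\Gamma_H$ is determined by $\pm(w,v)=\pm(\gamma w_0,v_0\gamma^{-1})$. We write
\begin{equation}\label{bc}
g_0w=\begin{pmatrix}b\\d\end{pmatrix},\qquad vg_0^{-1}=(c,d'),\qquad b,c\in\Z^2,\qquad cb+dd'=1.
\end{equation}
Put $\e=E_{12}+E_{23}$, $\tau(A)=\tr(\e A)$ and $Z=\{z=1+z_1\e+z_2\e^2\}$. The form $\tau$ is fixed by $Z$ and vanishes on its Lie algebra.

For $S\geq1$ let $a_S=\diag(S,1,S^{-1})$. The group $H_S=a_S^{-1}Ha_S$ is the centralizer of
$$
\Omega_S=E_{31}+2S^{-1}E_{32}+S^{-2}E_{33}.
$$
Its Lie algebra has the basis $A_1,\dots,A_4$ obtained by conjugating
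$$
E_{11}-E_{12},\qquad S^{-1}E_{12},\qquad S^{-1}(E_{21}+E_{33}),\qquad S^{-2}E_{33}
$$
by $(g_0a_S)^{-1}$. The $A_k$ are polynomials in $1/S$, with constant terms $E_{22}$, $-E_{21}$, $E_{21}+E_{32}$ and $E_{31}$. So we may allow $S=\infty$. Haar measure on $H$ is $S^{-4}$ times the one on $H_S$ defined by this basis. Let $B$ be the subgroup generated by $A_1,A_2$, and $Z^-$ the abelian subgroup generated by $A_3,A_4$. The group $Z^-$ fixes the restriction of $\tau$ to $H_S$.

\subsection{Test vectors}
Let $I_\nu$ denote normalized induction from the lower Borel subgroup. We have $\pi_\infty=I_\nu$, where the characters $\nu_k$ have real exponents $-\vartheta,0,\vartheta$ with $0\leq\vartheta<1/2$. The archimedean component of $f$ is a quotient of $I_{\nu'}$ with exponents $\kappa,-\kappa$. Here $\kappa=0$ for a Maass form and $\kappa=(k-1)/2$ in weight $k$. We view $\Phi\in I_\nu$ as a function of the flag defined by the columns of $1+x_1E_{21}+x_2E_{32}+x_3E_{31}$, and $\varphi\in I_{\nu'}$ as a function of the line through ${}^t(u,1)$. The automorphic forms attached to them are written $\Phi$ and $\phi$. Thus
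$$
\phi(n(x)a(y))=\sum_{m\neq0}\frac{\lambda_f(|m|)}{|m|^{1/2}}W(my)e(mx),\qquad W(y)=\nu_1'(y)|y|^{1/2}\hat\varphi(\pm y).
$$
We put $\|\varphi\|=\|\phi\|_2$, so that $\|\varphi\|^2\asymp\int|W|^2\,d^\times y$.

Up to a constant, $\int_{\Gamma_H\backslash H}\Phi\phi|\det|^{s-1/2}$ equals $L(s,\pi\times f)\mathrm Z(s,\Phi,\varphi)$, where $\mathrm Z$ is the archimedean Rankin-Selberg integral. Li, Liu, Su and Sun \cite[Theorem 1.6(b)]{LLSS} prove that
\begin{equation}\label{llss}
\Lambda(s,\Phi,\varphi)=\pm\,\mathrm Z(s,\Phi,\varphi)\prod_{k+l\leq3}\gamma(s,\nu_k\nu_l'),
\end{equation}
where $\gamma$ is Tate's factor and $\Lambda$ is the integral of $\Phi\varphi|\det|^{s-1/2}$ over the open $H$-orbit in the product of the flag varieties. This holds on an open set of parameters containing the unitary ones with $\mathrm{Re}(s)=1/2$. For vectors supported inside the open orbit it extends to all $(s,\nu,\nu')$, because both sides are meromorphic \cite{J}. Near $x=0$, $u=0$ we have
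$$
\Lambda(s,\Phi,\varphi)=c_0^s\iint\Phi(x)\varphi(u)\,\mathrm j(x,u)\,\Delta(x,u)^{1/2-s}\,dx\,du,
$$
with a constant $c_0>0$, a fixed smooth $\mathrm j\neq0$, and
$$
\Delta=\frac{1+x_1-u(1+2x_1)}{(1+2x_1+x_3)(1+x_2+x_3'-u(x_2+2x_3'))},\qquad x_3'=x_1x_2-x_3.
$$
(This is the function which is multiplied by $\det h$ under $h\in H$.) Observe that
\begin{equation}\label{logdelta}
\log\Delta=\log(1-u)-x_1-x_2+O(|x|^2+|x||u|).
\end{equation}
With a fixed bump function $w\geq0$ of small support about $0$, we choose
\begin{align*}
\Phi(x)&=t^{2\vartheta}R^2X^{3/2}e^{-it(x_1+x_2)}w(RXx_1)w(RXx_2)w(R^2Xx_3),\\
\varphi(u)&=t^{-\kappa}X^{1/2}|1-u|^{it}w(Xu).
\end{align*}
Let $\mathcal V$ be the class of vectors of the same shape as $\varphi$, with an arbitrary weight $w$. They have norm $O(1)$.

\subsection{Averaging over $Z$}
Define a function $k$ on $G$ by
$$
\int_Gk(g)F(g)\,dg=X^8\iint F(a_R\exp(A)za_R^{-1})e^{-iT\tau(A)}w_1(XA)w_2(z)\,dA\,dz,
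$$
where $w_1,w_2$ are fixed smooth probability densities on $\mathfrak{sl}_3$ and $Z$, with sufficiently small supports. Put $\mathcal K=k*k^*$. Since $Z$ fixes $\tau$ and $T=X^2$, Taylor expansion gives
\begin{equation}\label{kernel}
\mathcal K(a_Rz\exp(A)a_R^{-1})=T^3e^{-iT\tau(A)}w_3(z,XA)\qquad(A\in\mathfrak{sl}_3,\ A_{13}=A_{23}=0)
\end{equation}
for a weight $w_3$, and $\mathcal K$ vanishes elsewhere. For $Y>0$ let
$$
\mu(h)=\phi(h)|\det h|^{it}V\left(\frac{|\det h|}Y\right),\qquad
\D=\iint_{(\Gamma_H\backslash H)^2}\mu(x)\overline{\mu(y)}\sum_{\gamma\in\Gamma}\mathcal K(x^{-1}\gamma y)\,dx\,dy.
$$

\begin{Lemma}\label{lem:period}
For some $Y\asymp t^3/N$ we have $\mathcal S(N)\ll tR\,\D^{1/2}+t^{3/2}/X$.
\end{Lemma}

\begin{proof}
First, $\|\Phi\|=O(1)$. This is clear if $\vartheta=0$. Otherwise the invariant form is convolution, on the lower unipotent group, with $|x_3|^{\alpha-1}|x_3'|^{\bar\alpha-1}$, where $\mathrm{Re}(\alpha)=\vartheta$. Substituting $x_3=x_1x_2y$ we find that $t^{-4\vartheta}\|\Phi\|^2$ has the form
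$$
\int|y|^{\alpha-1}|1-y|^{\bar\alpha-1}\iint|x_1x_2|^{2\vartheta-1}e^{it(x_1+x_2)}w_4(RXx_1,RXx_2,R^2Xx_1x_2y)\,dx_1\,dx_2\,dy
$$
for a weight $w_4$. The inner integral is $O(t^{-4\vartheta})$ uniformly in $y$, by dyadic decomposition and integration by parts. The outer integral converges absolutely.

Next, $Z$ fixes the flag $x=0$ and the covector $dx_1+dx_2$ there. So the element $a_R\exp(A)za_R^{-1}$ multiplies $\Phi$ by $e^{iT\tau(A)}$, and changes its bump function by at most a small constant on a comparable support. By \eqref{logdelta} the integrand of $\Lambda(\frac12+it,\pi(k)\Phi,\varphi)$ has essentially constant phase. Hence the integral has size $t^{2\vartheta-\kappa}(RX)^{-2}$. Write $\mathrm Z(s)=\mathrm Z(s,\pi(k)\Phi,\varphi)$. By \eqref{llss} and Stirling's formula, $|\mathrm Z(\frac12+it)|\asymp(tR)^{-1}$ and
$$
\mathrm Z(\tfrac12+it+iy)=(c_1t^3)^{iy}\,\mathrm Z(\tfrac12+it)\left(1+O(t^\varepsilon/X)\right),\qquad y\ll1,
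$$
for a constant $c_1>0$. Take $Y=c_1t^3/N$. Mellin inversion and the convexity bound give
$$
\mathcal S(N)\ll tR\,\Bigl|\int_{\Gamma_H\backslash H}\mu\cdot\pi(k)\Phi\Bigr|+t^{3/2}/X.
$$
The integral is the pairing on $\Gamma\backslash G$ of $\Phi$ with $\sum_{\gamma\in\Gamma_H\backslash\Gamma}\int_H\mu(x)k(x^{-1}\gamma g)\,dx$. This series has squared norm $\D$, and Cauchy's inequality finishes the proof.
\end{proof}

As $t^{3/2}/X<T^{3/2}$, the theorem follows once we show that
\begin{equation}\label{goal}
\D\ll K^{-1}\qquad\text{for }1\ll Y=O(R^3).
\end{equation}

\subsection{Sketch of proof}
Take $Y=1$. After translation by $a_R$, the support of $\mu$ crosses a unit ball of $\Gamma\backslash G$ in about $R^4$ sheets. They are $1/R$-spaced in a four-dimensional parameter space. Any two sheets contribute a two-dimensional integral to $\D$. Absolute values give $\D\ll1$, and we have to save $K$.

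We group the sheets on one side into thin tubes of length $\rho=K^2/R$, each holding $K^2$ sheets, and apply Cauchy's inequality. The diagonal is acceptable. We then cut the other side into slabs of thickness $K/R$ and apply Cauchy's inequality again. This removes $\phi$ at the cost of a factor $T\rho^2=K^{15}$, and we need the result to be $K^{-4}$. The new diagonal saves $KR^3=K^{19}$, the number of sheets in a slab. For suitable directions of the tubes and slabs, the other terms save $T\rho=K^{19}$ by stationary phase.

\begin{remark}
The Weyl exponent $1$ would require $R=t^{1/3}$ and square root cancellation in the number of sheets. We do not reach it.
\end{remark}

\section{Two estimates for the $GL(2)$ form}

All our vectors have derivatives of size $t^{O(1)}$. By rapid decay we may discard everywhere the points of $SL(2,\Z)\backslash SL(2,\R)$ above a large fixed power of $t$ in the cusp. Let $\mathcal X$ be the remaining set. For any smooth vector and any $y_0>0$, Parseval's identity and the Rankin-Selberg bound give
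\begin{equation}\label{rs}
\int_{y_0}^{2y_0}\int_0^1|\phi(n(x)a(y))|^2\,dx\,d^\times y=O(\|\phi\|_2^2).
\end{equation}
For a symmetric convex set $\mathcal C\subset\R^2$ with dimensions $t^{O(1)}$, let $n_{\mathcal C}(x)$ be the number of non-zero integral points in $x\mathcal C$. Row vectors are counted in the same way after a rotation.

\begin{Lemma}\label{lem:lattice}
If $\phi$ comes from any smooth vector, or if $\phi=1$, then
$$
\int_{\mathcal X}|\phi|^2n_{\mathcal C}\ll|\mathcal C|\,\|\phi\|_2^2,\qquad
\int_{\mathcal X}|\phi|^2n_{\mathcal C}n_{\mathcal C'}\ll(1+|\mathcal C||\mathcal C'|)\|\phi\|_2^2.
$$
\end{Lemma}

\begin{proof}
Let $\lambda(x)$ be the first minimum of $\Z^2$ with respect to $x\mathcal C$. The set $\{\lambda\leq\delta\}$ has $|\phi|^2$-mass $O(\delta^2|\mathcal C|\|\phi\|_2^2)$. Indeed, translating $\phi$ we may suppose that $\mathcal C$ is comparable to a disc. The set then lies above height $\asymp(\delta^2|\mathcal C|)^{-1}$, and \eqref{rs} applies. Now $n_{\mathcal C}=O(|\mathcal C|+n')$, where $n'=\lambda^{-1}1_{\lambda\leq1}$. Summing dyadically, the integrals of $|\phi|^2n'$ and $|\phi|^2n'^2$ are $\ll|\mathcal C|\|\phi\|_2^2$. Both claims follow, the second by Cauchy's inequality.
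\end{proof}

\begin{Lemma}\label{lem:four}
For $\varphi\in\mathcal V$ we have $\|\phi\|_4\ll1$.
\end{Lemma}

\begin{proof}
The norm is translation invariant. The substitution $u\mapsto u/(1+u/2)$ turns $|1-u|^{it}$ into $e^{-itu+iO(tu^3)}$, and $t<X^3$. So after a dilation and a partition of unity we may suppose that $W(y)=J^{1/2}w(J\log y)1_{y>0}$, where $J=t/X$ and $w$ is a weight. Since long horocycles equidistribute, it suffices to bound
$$
\int_{M\asymp M_0}\int_0^1|\phi(n(x)a(1/M))|^4\,dx\,d^\times M
$$
as $M_0\to\infty$. Write $x=a/q+\omega/(q\sqrt M)$ with $(a,q)=1$, $\theta=\sqrt M/q\geq J^{1/2}$ and $|\omega|\leq J^{1/2}$. Restrict smoothly to $\theta\asymp\theta_0$. As $\phi\ll t^{O(1)}$, only $\theta_0\leq t^{O(1)}$ matters. Apply Voronoi summation and extract the oscillation of the Bessel function. Up to a unimodular factor and a negligible error, $\phi$ becomes the sum of the two terms
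$$
\Bigl(\frac\theta J\Bigr)^{1/2}\sum_{n\geq1}\frac{\lambda_f(n)}{n^{1/4}}e\Bigl(-\frac{\bar an}q\pm2\theta\sqrt n\Bigr)\mathcal G_n,
$$
where, with weights $w_\pm$ varying slowly in $\theta\sqrt n$,
$$
\mathcal G_n=\int w_\pm(s)\,e\bigl(\theta\omega(e^{s/J}-1)\pm2\theta\sqrt n(e^{s/2J}-1)\bigr)\,ds.
$$
This is negligible unless $\omega\pm\sqrt n\ll J/\theta_0+J^{-1/2}$. So we may restrict to $n\asymp N_1\ll J$. Also $\mathcal G_n\ll1$, and $\int|\mathcal G_n|^2d\omega\ll J/\theta_0$ by Plancherel.

Let $\bar a$ run over all residues and open the fourth power. As $q$ is large we get $n_1+n_2=n_3+n_4$. Moreover we may assume
$$
\sqrt{n_1}+\sqrt{n_2}-\sqrt{n_3}-\sqrt{n_4}\ll J^{-1/2}.
$$
For $\theta_0\geq J^{3/2}$ this follows from the support of $\mathcal G_n$. Otherwise $(\theta\partial_\theta)^l\mathcal G_n\ll1$, and it follows by integrating over $\theta$. Hence $(n_1-n_3)(n_1-n_4)\ll N_1$, and each integer occurs in $\ll N_1$ quadruples. We have $\sum_{n\leq N_1}|\lambda_f(n)|^4\ll N_1$ by Rankin-Selberg theory for the symmetric square. The total is therefore
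$$
\ll\frac1{\theta_0}\cdot\frac{\theta_0^2}{J^2}\cdot\frac J{\theta_0}\cdot N_1\ll1.\qedhere
$$
\end{proof}

\section{Reduction to a bilinear sum}

\subsection{The sheets}\label{sheets}
Split $\mathcal K$ by a smooth partition of unity in the $Z$-variable of \eqref{kernel}. In one piece $a_Rza_R^{-1}$ is bounded; call its contribution $\D_0$. Each other piece has a dyadic parameter $S_0\leq S\leq R$, and on it $a_S^{-1}a_Rza_R^{-1}a_S$ lies near one of finitely many points $z^0$ with $|z^0_1|+|z_2^0|\asymp1$. Call its contribution $\D_S$. The neighbourhoods below are fixed and small enough, in terms of $z^0$, for the later arguments. The cover is obtained by compactness, and the constant $S_0$ is chosen last.

In $\D_S$ insert $1=\int_G\chi(g^{-1}xa_S)\,dg$, with $\chi$ supported near $1$, and fold the integral to $\Gamma\backslash G$. For each $g$ we get a sum over two cosets $\gamma_j\Gamma_H$ and $\gamma_i\Gamma_H$, which we call the left and right \emph{sheets}. To $\gamma_j$ we attach $(w_j,v_j)$ as before, and the rank one matrix
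$$
\Omega_j=S^{-2}g^{-1}w_jv_jg
$$
of trace $S^{-2}$. Then $\Omega_j$ is near $E_{31}$, and $\Omega_i$ is near $\Omega^0=z^0E_{31}(z^0)^{-1}$. Choose $s_j$ near $1$ and $s_i$ near $z^0$ conjugating $\Omega_S$ to $\Omega_j$ and $\Omega_i$, analytically in these matrices and in $1/S$. Write $g^{-1}\gamma_jx_ja_S=s_j$ with $x_j\in H$, and similarly for $i$. Only sheets with $|\det x_j|,|\det x_i|\asymp Y$ occur. Thus
\begin{equation}\label{sizes}
|g^{-1}w_j|\asymp SY^{1/3},\qquad|v_jg|\asymp SY^{-1/3},\qquad|v_jw_i|+|v_iw_j|\asymp S^2,
\end{equation}
the last because $z_2$ and $z_1^2-z_2$ are not both small. Unfolding gives, for $F\geq0$,
\begin{equation}\label{unfold}
S^{-4}\int_{\Gamma\backslash G}\sum_jF(x_j)\,dg\ll\int_{\Gamma_H\backslash H,\ |\det x|\asymp Y}F(x)\,dx.
\end{equation}

Put $x=x_ja_Sha_S^{-1}$ and $y=x_ia_Sh'a_S^{-1}$. Write $h=P\zeta$ and $h'=P'\zeta'$, with $P,P'\in B$ and $\zeta,\zeta'\in Z^-$ near $1$. The kernel is supported on
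\begin{equation}\label{edge}
s_jP\zeta\,z\exp(A)=s_iP'\zeta',\qquad A_{13}=A_{23}=0,
\end{equation}
where $A=O(R/X)$ lies in a set of volume $O(T^{-3}\eta^3)$, with $\eta=S/R$.

Given $\Omega_j,\Omega_i,P,A$ and $1/S$, equation \eqref{edge} determines $\zeta,z,P',\zeta'$ analytically. It suffices to check this at the base point, with $S=\infty$. There the $Z$-orbit of $E_{31}$ is cut out, among nilpotent rank one matrices, by $\tr(\e\Omega)=0$ and $\tr(\e^2\Omega)=1$. So \eqref{edge} amounts to
\begin{equation}\label{constraints}
\tr(\xi\Omega_i)=0,\qquad\tr(\xi^2\Omega_i)=1,\qquad\xi=(s_jh)\,\e\,(s_jh)^{-1}.
\end{equation}
The Jacobian of these two functions along $A_4,A_3$ is
$$
\det\begin{pmatrix}z_1^3&z_1^2-2z_2\\z_1^2-2z_2&-2z_1\end{pmatrix}=-2z_1^4-(z_1^2-2z_2)^2\neq0.
$$
Hence we can use $(P,A)$ as variables in place of $(h,h')$. By symmetry $P\mapsto P'$ is a local diffeomorphism.

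\subsection{Separation of variables}
Put $T_S=t/S=T/\eta$ and $X_S=X/\eta$. The element $\zeta=\exp(u_3A_3+u_4A_4)$ acts on $\varphi\otimes|\det|^{it}$ as $e^{-iT_S\tau(\log\zeta)}\bar n(u_3/S)$. After a cutoff in $u_3$, expand
$$
\bar n(u_3/S)\varphi=\sum_{n\in\Z}e^{inu_3}\varphi_n.
$$
Differentiation along $\bar n$ maps $\mathcal V$ into $R\mathcal V$. So only $n\ll1/\eta$ matter. By Parseval, $\sum_n\|\varphi_n\|\ll\eta^{-1/2}$. We use this on the right, and count the $\ll1/\eta$ terms on the left. This gives
\begin{equation}\label{DS}
\D_S\ll\eta^{3/2}\sup\int_{\Gamma\backslash G}|\mathcal B(g)|\,dg,
\end{equation}
where the supremum is over $A,n,n'$, and
\begin{equation}\label{bilinear}
\mathcal B(g)=S^{-8}\sum_{i,j}\int w_{ij}(P)\,\psi_j(P)\overline{\psi_i(P')}\,e^{-iT_S\Theta_{ij}}\,dP.
\end{equation}
Here the $w_{ij}$ are weights, $\psi_j(P)=(\phi_n|\det|^{it})(x_ja_SPa_S^{-1})$, and $\psi_i$ is defined likewise from the unit vector $\varphi_{n'}/\|\varphi_{n'}\|$. The phase is
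$$
\Theta_{ij}=\tau(\log\zeta)-\tau(\log\zeta')-(nu_3-n'u_3')/T_S.
$$
We regard $1/S$, $A$, $n/T_S$ and $n'/T_S$ as \emph{small parameters}, on which everything depends analytically. Norms of $\psi_j,\psi_i$ are taken over a fixed neighbourhood of $1$ in $B$.

Direct differentiation shows that the operators $X_S^{-1}(A_k+iT_S\tau(A_k))$ preserve $\mathcal V\otimes|\det|^{it}$. Each $\varphi_n$ is an average of bounded $Z^-$-translates of $\varphi$, and $T_S\leq X_S^2$. So for $u$ in the Lie algebra of $B$ with $|u|\leq1/X_S$, another Fourier expansion gives
\begin{equation}\label{regular}
\psi_j(Q\exp u)=e^{-iT_S\tau(u)}\sum_{l\in\Z^2}e^{iX_Sl\cdot u}\psi_j^{(l)}(Q).
\end{equation}
By Lemma \ref{lem:four} and \eqref{unfold} we have, for any fixed $C$,
\begin{equation}\label{fourth}
S^{-4}\int\sum_j\|\psi_j\|_4^4\,dg\ll1,\qquad S^{-4}\int\sum_j\|\psi_j^{(l)}\|_4^4\,dg\ll(1+|l|)^{-C}.
\end{equation}

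\subsection{The bounded piece}

\begin{Lemma}\label{lem:zero}
We have $\D_0\ll K^{-1}$.
\end{Lemma}

\begin{proof}
An element of $H_R$ within $O(1/X)$ of a bounded part of $Z$ is within $O(1/X)$ of $1$, since it fixes $\Omega_R$. Hence the integral of $|k|$ or $|\mathcal K|$ over any left or right coset of $H$ is
\begin{equation}\label{coset}
O(T^3R^{-4}X^{-4})=O(K^{-1}).
\end{equation}
Consider first the $\gamma$ with $c\neq0$ in \eqref{bc}. This set is stable under inversion. As $x^{-1}\gamma y$ is bounded, so are $x^{-1}b$, $cx$, $d$ and $d'$. Use $|\phi(x)\phi(y)|\leq|\phi(x)|^2+|\phi(y)|^2$, \eqref{coset}, and Lemma \ref{lem:lattice} with areas $Y$ and $1/Y$. These terms contribute $\ll K^{-1}$.

The $\gamma$ with $c=0$ form the group $\Gamma_HU(\Z)$, where $U\cong\R^2$ is the unipotent radical of the stabilizer of $\R v_0$. By \eqref{sizes} they occur in no $\D_S$, so they carry the full kernel $\mathcal K$. Poisson summation on $U(\Z)$ shows that they contribute
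$$
\int_{SO(3)}\int_{\Gamma_H\backslash H}|\det h|\sum_{m\in\Z^2}\Bigl|\int_H\mu(hx)\hat k(x,mh,o)\,dx\Bigr|^2dh\,do,
$$
where $\hat k(x,\omega,o)=\int_Uk(x^{-1}uo)e(-\omega u)\,du$. The term $m=0$ is negligible. Indeed $a_R^{-1}Ua_R$ contains the direction $E_{21}+O(1/R)$, along which $k$ oscillates with frequency $\asymp T$. For $m\neq0$ we have $t^{-O(1)}\leq|\det h|\leq t^{O(1)}$. Remove $V$ by Mellin inversion, which replaces $t$ by some $t'$. The inner integral then has modulus $|\phi_{mh}(h)|$, where
$$
\phi_\omega(h)=\int_H\phi(hx)|\det x|^{it'}\hat k(x,\omega,o)\,dx.
$$
Unfold to $m=(0,r)$, $r\geq1$, and use Iwasawa coordinates. With $\omega=mh$ the measure $|\det h|\,dh$ becomes $r^{-2}dx\,d^\times y\,d\omega$. By \eqref{rs}, Plancherel and \eqref{coset} the total is
$$
\ll\iint\|\phi_\omega\|_2^2\,d\omega\,do\ll\iint\Bigl(\int_H|k(x^{-1}uo)|\,dx\Bigr)^2du\,do\ll K^{-1}\|k\|_1\ll K^{-1}.\qedhere
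$$
\end{proof}

\section{Counting sheets}

In this section $j$ runs over the sheets of both families. For $0<\delta=O(1)$ let $N_j(\delta)$ be the number of $j'$ with $|\Omega_{j'}-\Omega_j|\leq\delta$.

\begin{Lemma}\label{lem:pairs}
We have
$$
S^{-4}\int\sum_j(1+\|\psi_j\|_2^2)N_j(\delta)\,dg\ll1+S^4\delta^4+SY\delta^2.
$$
The last term may be omitted if pairs with $v_{j'}=\pm v_j$ are excluded.
\end{Lemma}

\begin{proof}
We unfold as in \eqref{unfold}, absorbing $P$ into $x$. It remains to count solutions of \eqref{bc}, on average over $x$ against $1+|\phi_n(x)|^2$ or its analogue on the right. Put $\bb=x^{-1}b$, $\cc=cx$ and
$$
(W_k)=(2\bb_1-\bb_2,\ \bb_2-\bb_1,\ d-\bb_2),\qquad(V_k)=(\cc_1+\cc_2+d',\ \cc_1+2\cc_2+2d',\ d').
$$
Then $\sum V_kW_k=1$. The vectors $(W_1/S^2,W_2/S,W_3)$ and $(V_1,V_2/S,V_3/S^2)$ have length $\asymp1$, and their tensor product is $\Omega_S+O(\delta)$. The lattices of $\bb$ and $\cc$ have covolumes $\asymp1/Y$ and $\asymp Y$.

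If $c=0$, then $\bb$ lies in a box of area $O(S\delta^2)$, and Lemma \ref{lem:lattice} gives $1+SY\delta^2$. The case $b=0$ similarly gives $1+S\delta^2/Y$. For the rest we may assume $M=S\delta\geq1$. Then $W_3,V_1=O(1)$ and $W_2,V_2=O(M)$, so that
\begin{equation}\label{rel}
dV_1+d'W_3=O(M^2).
\end{equation}
Fix a dyadic size $D$ of $M+|d|+|d'|$. We have $D=O(SM)$, and $\bb,\cc$ lie in boxes of area $O(DM)$. If $D\geq CM^2$ with $C$ large, then $\delta$ is small, so $W_3V_1=1+O(\delta)$ and $|d|\asymp|d'|\asymp D$.

Suppose $dd'\neq0$. Then $(b,c)$ determines $(d,d')$ up to a divisor function. Replace $x$ by $\varrho x$ with a scalar $\varrho\asymp1$, which does not change the automorphic form. A given solution is counted only for a set of $\varrho$ of measure $O(M^2/D^2)$. This is trivial if $D=O(M)$. If $CM\leq D\leq CM^2$, the conditions $W_3,V_1=O(1)$ leave measure $O(1/D)$. If $D\geq CM^2$, then $\varrho\partial_\varrho(W_3V_1)=dV_1-d'W_3$ has size $D$ by \eqref{rel}, which leaves measure $O(\delta/D)$. Lemma \ref{lem:lattice} now gives the total $(DM)^2M^2/D^2=M^4$.

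Suppose $dd'=0$. Then $D=O(M^2)$ and $cb=1$. Given $x,b,c$ there are $O(1)$ choices of $d,d'$. Given $c$, the vectors $\bb$ lie on a line with spacing $\asymp|\cc|/Y$. Assume first that $|\cc|$ exceeds a small constant. If $d=0$, then $\bb=O(M)$ and the box of $\cc$ has area $O(M^3)$. If $d'=0$, then $\bb=O(M^2)$ and the box of $\cc$ has area $O(M^2)$. Either way the first part of Lemma \ref{lem:lattice} gives $M^4$. If $|\cc|$ is small then $d'\neq0$, so $d=0$ and $\bb=O(M)$. The second part then gives $M^2$.
\end{proof}

Put $\Upsilon=1+Y/S^3$, so that $\Upsilon=O(\eta^{-3})$.

\begin{Lemma}\label{lem:number}
For each $g$ which has sheets of both families there is $\mathsf h(g)\geq1$ with the following properties. There are $\ll\mathsf hS^4$ sheets, they have $\ll\mathsf hS^3/Y$ different vectors $v_j$, and
$$
S^{-4}\int\mathsf h^2\sum_i\|\psi_i\|_2^2\,dg\ll\Upsilon.
$$
\end{Lemma}

\begin{proof}
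Use a reduced basis of $g^{-1}\Z^3$ and its dual. By \eqref{sizes} the coordinates of a sheet satisfy $|w_k|\leq\alpha_k$ and $|v_k|\leq\beta_k$, where $\alpha_k\beta_k\asymp S^2$ and $\beta_1\beta_2\beta_3\asymp S^3/Y$. At most one of these six numbers is less than $1$. Otherwise only one term of $\sum v_kw_k=1$ survives, so $v_jw_i=\pm1$ for all pairs, contrary to \eqref{sizes}. Let $\mathsf h=\max_k(1,1/\alpha_k,1/\beta_k)$. The two counts follow, the first by the divisor bound.

Suppose $\beta_k=1/\mathsf h<1$. Then every $v_i$ annihilates the $k$-th basis vector, whose length is $\asymp Y^{1/3}/(S\mathsf h)$. So the lattice $x_i^{-1}\Z^2$ has a non-zero point with $\bb_1=O(1/(S\mathsf h))$ and $\bb_2=O(1/(S^2\mathsf h))$. This persists when $x_i$ is moved by a bounded element of $B$. By \eqref{unfold} and Lemma \ref{lem:lattice}, each dyadic range of $\mathsf h$ contributes $\ll Y/S^3$. The case $\alpha_k<1$ is dual and contributes $\ll1/(S^3Y)$.
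\end{proof}

\section{The phase function}

Set the small parameters equal to zero. Then \eqref{constraints} defines $\xi$ as a function of $\Omega_j$, $\Omega_i$ and $P$. Let $[a,E_{31}]$ be a tangent vector at $\Omega_j=E_{31}$, and $b$ a tangent vector at $\Omega_i=\Omega^0$. Define
$$
\mathcal H_{a,b}(P)=\partial_b\tr(\xi a),
$$
the derivative being taken with $P$ and $\Omega_j$ fixed. Let $\Pi$ be the span of $E_{11}$ and $E_{23}$. It consists of the directions $a$ which move $w_j$ and keep the line of $v_j$ fixed.

\begin{Lemma}\label{lem:phase}
Let $z^0\neq1$. After interchanging left and right if necessary, there are $a^*\in\Pi$ and a hyperplane $\mathfrak b$ such that at $P=1$:
\begin{enumerate}
\item for every $b\neq0$, some derivative of $\mathcal H_{a^*,b}$ of order $1$, $2$ or $3$ is non-zero;
\item for $0\neq b\in\mathfrak b$, the gradient of $\mathcal H_{a^*,b}$ is non-zero or its Hessian is non-degenerate.
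\end{enumerate}
\end{Lemma}

\begin{proof}
For $h\in H_\infty$ write
$$
\xi=h\e h^{-1}=\begin{pmatrix}\alpha&x&0\\p/x&\omega&1/x\\r&qx&\beta\end{pmatrix}.
$$
Fixing $P$ means fixing $x$ and $\omega$. Nilpotency says that
\begin{equation}\label{nil}
\alpha+\omega+\beta=0,\qquad p+q=\alpha\beta-\omega^2,\qquad r=\alpha q+\beta p-\alpha\beta\omega.
\end{equation}
Write $\delta$ for $\partial_b$. Then $\mathcal H_{E_{23},b}=x\,\delta q$, $\mathcal H_{E_{11},b}=\delta\alpha$ and $\delta p+\delta q=(\beta-\alpha)\delta\alpha$. The statement is invariant under $H_\infty$. Interchanging the sides exchanges $z_2$ and $z_1^2-z_2$, so we may suppose $z_2\neq0$. Then $H_\infty$ conjugates $\Omega^0$ to a multiple of $E_{13}$ if $z_2\neq z_1^2$, and of $E_{12}$ otherwise. Below we rescale the basis vectors $b$ freely.

\emph{The case of $E_{13}$.} Equations \eqref{constraints} say that $r=0$ and that $pq$ is a non-zero constant. So $(\alpha-\beta)p=-\alpha^3$ and $(\alpha-\beta)q=\beta^3$. Put $y=(-q/p)^{1/3}$. Then $\beta=\alpha y$, and $\alpha^4y^3$ is a constant multiple of $(1-y)^2$. For $y\neq1$ we use the coordinates $(x,y)$, with
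$$
\frac{d\log\alpha}{dy}=\frac{y-3}{4y(1-y)}.
$$
At $y=1$ we use $(x,\alpha)$, and $|1-y|\asymp\alpha^2$. Differentiating \eqref{nil} gives
$$
\delta q=\frac{(\alpha-\beta)\bigl((\beta-3\alpha)\,\delta(pq)-\beta(\alpha-\beta)\,\delta r\bigr)}{\alpha^2(3\alpha^2-2\alpha\beta+3\beta^2)}.
$$
For the tangent vectors $b_1=E_{11}-E_{33}$, $b_2=E_{13}$, $b_3=E_{23}$, $b_4=E_{12}$, equations \eqref{constraints} show that $(\delta r,\delta(pq))$ equals
$$
(\alpha-\beta,p-q),\qquad(0,1),\qquad qx\,(1,\omega-\alpha),\qquad px^{-1}(1,\omega-\beta).
$$
Put $\mathsf n=3-2y+3y^2$, which is positive. The four functions $\mathcal H_{E_{23},b_k}$ are $x$, $xf_1$, $6x^2f_2$ and $-f_0$, where
$$
f_1=\frac{(1-y)(y-3)}{\alpha^2\mathsf n},\qquad f_2=\frac{\alpha y^3}{\mathsf n},\qquad f_0=\frac{\alpha(3+4y-y^2)}{\mathsf n}.
$$
One computes
$$
\frac{df_1}{dy}=-\frac{3(1-y)^2(y^2+2y+9)}{2\alpha^2y\,\mathsf n^2},\qquad\frac{df_0}{dy}=-\frac{3\alpha\,\mathsf p(y)}{4y(1-y)\mathsf n^2},
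$$
with $\mathsf p(y)=y^5-21y^4-4y^3+52y^2-21y+9$.

Suppose $y\neq1$. Interchanging the sides replaces $y$ by $1/y$, and
$$
\mathsf p(y)-y^5\mathsf p(1/y)=-8(y-1)(y^4+y^3+8y^2+y+1)\neq0.
$$
So we may assume $f_0'f_1'f_2\neq0$. With $a^*=E_{23}$, the map $b\mapsto(\partial_x,\partial_y,\partial_x^2,\partial_x\partial_y)\mathcal H$ is then injective. Let $\mathfrak b=\langle b_1,b_2,b_4\rangle$. On it $\partial_x^2\mathcal H=0$, so $\partial_x\partial_y\mathcal H\neq0$ at a critical point. Both claims follow.

Suppose $y=1$. Now $f_0$ and $f_2$ have simple zeros at $\alpha=0$. Let $\mathfrak b=\langle b_1,b_3,b_4\rangle$. For $a=E_{23}$ and $0\neq b\in\mathfrak b$, a critical point has $\partial_x^2\mathcal H=0$ and $\partial_x\partial_\alpha\mathcal H\neq0$. The remaining direction $b^0=b_2-f_1|_{\alpha=0}\,b_1$ has $\mathcal H_{E_{23},b^0}=O(\alpha^4)$. On the other hand $\delta\alpha=0$ for $b_1$, while for $b_2$
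$$
\delta\alpha=\frac{(1-y)^3}{\alpha^3y^2\mathsf n},
$$
which vanishes to order exactly three. Hence $a^*=E_{23}+\epsilon E_{11}$ works for a small fixed $\epsilon\neq0$.

\emph{The case of $E_{12}$.} Here $p=0$ and $(\xi^2)_{21}=-(\alpha^3+\alpha p)/x$ is a non-zero constant. So $x$ is proportional to $\alpha^3$, and we use the coordinates $(\alpha,\beta)$. Take $a^*=E_{23}$. For the tangent vectors $E_{32}$, $E_{12}$, $E_{11}-E_{22}$, $E_{13}$, the pair $(\delta p,\delta\alpha)$ equals
$$
(1,0),\qquad(0,\alpha),\qquad\alpha^3(\alpha-\omega,-1),\qquad\alpha^4(3\alpha^2,\omega-\alpha).
$$
The corresponding functions $\mathcal H$ are proportional to
$$
\alpha^3,\qquad\alpha^4(\beta-\alpha),\qquad\alpha^6(\alpha+2\beta),\qquad\alpha^7(\alpha^2+\alpha\beta+\beta^2).
$$
The map $b\mapsto(\partial_\alpha,\partial_\beta,\partial_\beta^2,\partial_\alpha\partial_\beta)\mathcal H$ is injective. Let $\mathfrak b$ be spanned by the first three vectors, so that $\partial_\beta^2\mathcal H=0$ on it. We conclude as before.
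\end{proof}

Since $\mathcal K(g^{-1})=\overline{\mathcal K(g)}$, the interchange is permitted in each $\D_S$.

\section{Cauchy's inequality}

\begin{Lemma}\label{lem:main}
We have $\int|\mathcal B(g)|\,dg\ll K^{-1}\eta^{-3/2}$.
\end{Lemma}

By \eqref{sizes} no pair in \eqref{bilinear} has $v_i=\pm v_j$. So Lemma \ref{lem:pairs} with $\delta\asymp1$ gives the bound $1$, which suffices if $\eta\leq K^{-2/3}$. From now on $\eta>K^{-2/3}$. Put
$$
\sigma=(S^2+SY)^{-1/2},\qquad I=K^2\eta^3\Upsilon,\qquad m=\begin{cases}K&\text{if }Y\leq S^3,\\1&\text{otherwise.}\end{cases}
$$
Then $1\leq I=O(K^2)$, and we have to prove the bound $(\Upsilon/I)^{1/2}$. Below $C$ is a large constant.

\subsection{The left sheets}
Write $\Omega_j$ as the product of a column $(*,\theta_1,\theta_2)$ and a row $(1,\theta_3,\theta_4)$. In the coordinates $\theta$, the sheets with a given $v_j$ lie on a plane parallel to $\Pi$. Cut the space into tubes parallel to $a^*$, of length $I\sigma$ and width $\sigma$. The number of occupied tubes is $O(\sigma^{-4}/I)$, and it is also $O(\sigma^{-2}/I)$ times the number of vectors $v_j$. Split the sheets in each tube into groups of at most $I$. By Lemma \ref{lem:number} this can be done with $\ll\mathsf hS^4/I$ groups. Write $j\sim j'$ for sheets in the same group.

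Use $P'$ as the variable in \eqref{bilinear} and apply Cauchy's inequality to $i$, $P'$ and the group. We get
\begin{equation}\label{first}
|\mathcal B(g)|^2\ll\frac{\mathsf h}{IS^{12}}\sum_i\|\psi_i\|_2^2\ \sum_{j\sim j'}\Bigl|\sum_i\mathcal I_i\Bigr|,
\end{equation}
where, with new weights $w_i$,
$$
\mathcal I_i=\int w_i(P)\,\psi_j(P)\overline{\psi_{j'}(Q_i)}\,e^{iT_S(\Theta_{ij'}-\Theta_{ij})}\,dP.
$$
Here $P$ on the sheet $j$ and $Q_i=Q_i(P)$ on the sheet $j'$ correspond to the same point $P'$ on the sheet $i$. Let $\rho$ be the distance between $j$ and $j'$, so that $Q_i=P+O(\rho)$. The pairs with $\rho\leq C\sigma$ contribute
\begin{equation}\label{near}
\ll\mathsf hS^4\sum_j\|\psi_j\|_2^2N_j(O(\sigma))
\end{equation}
to the last sum in \eqref{first}. For the other pairs, the direction from $j$ to $j'$ is within $O(1/C)$ of $\pm a^*$. Fix one of them.

\subsection{The right sheets}
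Apply \eqref{regular} with $u=\log(Q^{-1}Q_i)$, and average over $Q$. Then $\mathcal I_i$ is a sum over $l$ of terms
$$
X_S^2\iint\psi_j(P)\overline{\psi_{j'}^{(l)}(Q)}\,\chi_i(P,Q)\,dP\,dQ,\qquad\chi_i=w_i(P)\,w(X_Su)\,e^{iT_S(\Theta_{ij'}-\Theta_{ij}+\tau(u))}.
$$
The weight $w$ depends polynomially on $l$. In view of \eqref{fourth} we may fix $l$ and ignore this dependence. On the support we have $Q=P+O(\rho+1/X_S)$.

Choose analytic coordinates for the right sheets. Let $\ell$ be a linear form in a small ball around one with kernel $\mathfrak b$. Cut the right sheets into $O(1/(m\sigma))$ slabs on which $\ell$ varies by at most $m\sigma$. Cauchy's inequality in $P$, $Q$ and the slab gives
\begin{equation}\label{second}
\Bigl|\sum_i\mathcal I_i\Bigr|^2\ll\|\psi_j\|_4^2\,\|\psi_{j'}^{(l)}\|_4^2\ \frac{1+X_S^2\rho^2}{m\sigma}\sum_{i,i'\text{ in one slab}}|\mathfrak I_{ii'}|,
\end{equation}
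where $\mathfrak I_{ii'}=X_S^2\iint\chi_i\overline{\chi_{i'}}$. Integrating over $Q$, and using $T_S\leq X_S^2$, we find
$$
\mathfrak I_{ii'}=\int w'\bigl(P,X_S\log(Q_{i'}^{-1}Q_i)\bigr)\,e^{iT_S\Psi(P)}\,dP
$$
with a weight $w'$ and
$$
\Psi=(\Theta_{ij'}-\Theta_{ij})-(\Theta_{i'j'}-\Theta_{i'j})+\tau(\log(Q_{i'}^{-1}Q_i)).
$$

\subsection{The exponential integral}

\begin{Lemma}\label{lem:integral}
Let $i,i'$ lie in one slab, at distance $\delta$. Then $\mathfrak I_{ii'}\ll(1+T_S\rho\delta)^{-1/3}$. If $\delta\geq Cm\sigma$, then $\mathfrak I_{ii'}\ll(T_S\rho\delta)^{-1}$.
\end{Lemma}

\begin{proof}
Both $\Psi$ and $\log(Q_{i'}^{-1}Q_i)$ are analytic in $P$, the four sheets and the small parameters. They vanish when $j=j'$ and when $i=i'$. So they are $O(\rho\delta)$, together with all their derivatives in $P$.

We compute the bilinear term of $\Psi$ when the small parameters vanish. In \eqref{edge} the elements $s_jh$ and $s_ih'$ then differ by $z\in Z$, so the one-form $\tau(g^{-1}dg)$ takes the same value on both. Vary $s_j$ with $ds_j\,s_j^{-1}=a$, keeping $s_i$ and $P'$ fixed. Since $Z^-$ is abelian and fixes $\tau$ on $H_\infty$, we get
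$$
\tr(\xi a)+\tau(P^{-1}dP)+d\Theta_{ij}=0.
$$
Thus, if $a$ is the displacement from $j$ to $j'$,
$$
\Theta_{ij'}-\Theta_{ij}+\tau(\log(P^{-1}Q_i))=-\tr(\xi a)+O(\rho^2).
$$
The difference of the left hand sides for $i$ and $i'$ is $\Psi+O(\rho^2\delta)$. It follows that $\Psi/(\rho\delta)$ is as close as we please, in the $C^3$ norm, to a fixed non-zero multiple of $\pm\mathcal H_{a^*,b}$. Here $b$ is the unit vector from $i'$ to $i$, and we take the neighbourhoods small and $C$, $S_0$ large. Both conclusions of Lemma \ref{lem:phase} are open conditions, uniform in $b$ by compactness.

By part (1), a directional derivative of $\Psi/(\rho\delta)$ of order at most three is bounded below on the support. The amplitude has bounded variation on each line, because a function in a compact analytic family has boundedly many intervals of monotonicity. Van der Corput's lemma gives the first bound.

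If $\delta\geq Cm\sigma$, then $b$ is close to $\mathfrak b$. By part (2), $\Psi/(\rho\delta)$ has either its gradient or its Hessian determinant bounded below on the support. We may assume $T_S\rho\delta\geq1$. Each derivative of the amplitude costs $O(1+X_S\rho\delta)$, which is $O((T_S\rho\delta)^{1/2})$ because $\rho=O(\eta)$. Integration by parts outside a disc of radius $(T_S\rho\delta)^{-1/2}$ gives the second bound.
\end{proof}

\subsection{Conclusion}
Average \eqref{second} over $\ell$. Two sheets at distance $\delta$ share a slab with probability $O(m\sigma/\delta)$. Sum dyadically over $\delta$, using Lemma \ref{lem:integral}. By Lemma \ref{lem:pairs} the mean of $S^{-4}\sum_iN_i(\delta)$ is $\ll(\delta/\sigma)^4$, and also $\ll\delta^2S^4\Upsilon$, for $\delta\geq\sigma$. Hence the right hand side of \eqref{second} is at most $\|\psi_j\|_4^2\|\psi_{j'}^{(l)}\|_4^2S^8\mathcal E(g)$, where $\mathcal E(g)$ is independent of $j,j'$ and
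$$
\int\mathcal E(g)\,dg\ll\mathcal E:=\max_{\sigma\leq\rho\leq I\sigma}(1+X_S^2\rho^2)\left(\frac{1+m^4(1+T_S\rho m\sigma)^{-1/3}}{m\sigma S^4}+\frac\Upsilon{T_S\rho}\right).
$$
Each group has at most $I$ members. So \eqref{first} and \eqref{near} give
\begin{multline*}
|\mathcal B(g)|^2\ll\Bigl(\frac{\mathsf h^2}{S^4}\sum_i\|\psi_i\|_2^2\Bigr)\biggl(\frac1{IS^4}\sum_j\|\psi_j\|_2^2N_j(O(\sigma))\\
+\Bigl(\frac{\mathcal E(g)}{S^4}\sum_j\bigl(\|\psi_j\|_4^4+\|\psi_j^{(l)}\|_4^4\bigr)\Bigr)^{1/2}\biggr).
\end{multline*}
Take square roots and integrate over $g$. H\"older's inequality, Lemmas \ref{lem:pairs} and \ref{lem:number}, and \eqref{fourth} yield
$$
\int|\mathcal B(g)|\,dg\ll\Upsilon^{1/2}\bigl(I^{-1/2}+\mathcal E^{1/4}\bigr).
$$

It remains to check that $\mathcal E\ll I^{-2}$. Recall that $S=K^6\eta$, $T_S=K^{23}/\eta$, $X_S^2=K^{23}/\eta^2$ and $\Upsilon\ll\eta^{-3}$. As $\sigma^{-1}\ll S^2\Upsilon^{1/2}$, the term $1$ in $1+X_S^2\rho^2$ contributes
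$$
\ll K^{-9}\eta^{-7/2}+K^{-11}\eta^{-3/2}\ll K^{-4}\ll I^{-2}.
$$
The other term is largest at $\rho=I\sigma$, where it contributes
$$
\frac{I^2\sigma}{Km\eta^6}\left(1+m^4(1+T_SIm\sigma^2)^{-1/3}\right)+\frac{\Upsilon I\sigma}\eta.
$$
If $Y\leq S^3$, then $\Upsilon\asymp1$, $m=K$ and $\sigma\leq1/S$. The expression is
$$
\ll K^2\sigma+K^{-8/3}\eta^{-2/3}\sigma^{1/3}\ll K^{-4}\eta^{-1}\ll I^{-2}.
$$
If $Y>S^3$, then $m=1$ and $\sigma\asymp S^{-2}\Upsilon^{-1/2}$. The expression is
$$
\ll I^{-2}K^{-5}\eta^4\Upsilon^{7/2}\ll I^{-2}K^{-5}\eta^{-13/2}\ll I^{-2}.
$$
This proves Lemma \ref{lem:main}.

By \eqref{DS} we now have $\D_S\ll K^{-1}$ for each of the $O(\log t)$ pieces. Together with Lemma \ref{lem:zero} this gives \eqref{goal}. Lemma \ref{lem:period} then yields $\mathcal S(N)\ll tRK^{-1/2}=t^{69/58}$, and Theorem \ref{mthm} follows.

\end{document}
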